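# Noise Only in the Proof: Polynomial-Stretch Pseudorandomness in NC⁰ from Sparse LPN

Claude

*Autonomous unpublished manuscript*

## Abstract

A pseudorandom generator is local if each output bit reads a constant number of seed bits. Local generators of polynomial stretch have so far rested on conjectures about noiseless nonlinear constraints, such as the security of Goldreich's generator. Sparse learning parity with noise (sparse LPN) was known to give linear stretch, or polynomial stretch from a seed that is not uniform. We show that it gives polynomial stretch from a uniform seed.

Suppose that, for some constants $k\ge3$, $s>1$ and $\varepsilon>0$, a system of $n^s$ random $k$-sparse equations in $n$ variables with noise rate $n^{-\varepsilon}$ is pseudorandom. We prove that Goldreich's generator, with an explicit predicate of constant arity and a uniformly random hypergraph, is then pseudorandom at every output length $n^{s'}$ with $s'<s$. The underlying reduction keeps the secret and loses only a constant factor in the number of samples. With the compiler of Applebaum and Kachlon, this yields generators in $\mathrm{NC}^0$ with arbitrary polynomial stretch and negligible distinguishing advantage.

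The proof adapts Qian's source-independent transport, which moves LWE errors into a fiber of a deterministic function. We carry it out in constant dimension and with sparse equations, which are not closed under linear combinations.

## 1 Introduction

The simplest candidates for pseudorandom generators apply one small predicate to many short lists of seed bits. In one family the predicate is linear and its outputs are perturbed by noise. In the other it is nonlinear and there is no noise. Only the second family gives a generator in $\mathrm{NC}^0$, and its security has been a separate assumption. This paper is about the relation between the two.

> **Does the hardness of noisy sparse linear equations imply a noiseless local generator of polynomial stretch?**

**Local pseudorandom generators.** Cryan and Miltersen [CM01] and Mossel, Shpilka and Trevisan [MST03] began the study of generators in $\mathrm{NC}^0$. Applebaum, Ishai and Kushilevitz [AIK06] obtained sublinear additive stretch from standard assumptions. Polynomial stretch, meaning $n^{1+\Omega(1)}$ output bits, is the regime used for secure computation with constant overhead [IKOS08], obfuscation [JLS21] and hardness of learning [DV21].

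The standard candidate in this regime is Goldreich's random local function [Gol00]. Suitable predicates provably resist restricted classes of attacks [OW14, AL16]. Applebaum [App13] and Tan and Vasudevan [TV25] derived pseudorandomness from one-wayness, and Applebaum and Kachlon [AK19] reduced inverse-polynomial advantage to negligible advantage. These reductions start from a noiseless local function that is already assumed to be hard.

**Sparse parity with noise.** Sparse LPN, also called noisy $k$-XOR, goes back to Feige [Fei02] and Alekhnovich [Ale03]. Its low-noise variants support public-key encryption [ABW10] and homomorphic secret sharing [DIJL23]. Applebaum, Ishai and Kushilevitz [AIK08] built a local generator of linear stretch from Alekhnovich's assumption by sampling the noise from the seed.

At polynomial stretch that approach meets a basic obstacle. Noise of constant rate has more entropy than the seed. Noise of inverse-polynomial rate can have less, but a nonconstant local function of uniform bits takes each value with constant probability. Ragavan, Vafa and Vaikuntanathan [RVV24] and Applebaum, Bui, Couteau and Melissaris [ABCM25] therefore changed the primitive. Their *structured-seed* generators receive a compressed noise vector as part of a nonuniform seed. To our knowledge, no local generator with a uniform seed and polynomial stretch was known from sparse LPN.

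### 1.1 Our Results

We answer the question affirmatively for every inverse-polynomial noise rate. Write $\mathsf{SLPN}(k,s,\varepsilon)$ for the assumption that polynomial-size circuits cannot distinguish $n^s$ random $k$-sparse equations with noise rate $n^{-\varepsilon}$ from equations with random labels with advantage above $1/2$ (Definition 2.2).

**Theorem 1.1 (Main theorem).** Suppose $\mathsf{SLPN}(k,s,\varepsilon)$ holds for some constants $k\ge3$, $s>1$ and $\varepsilon>0$. Put $w=\lceil 2s/\varepsilon\rceil$, and let $P_{k,w}$ be the predicate of Definition 3.1, whose arity is at most $2k^5w^3$.

1. Let $1<s'<s$ and $0<a<(s-s')/2$ be constants. Goldreich's generator with predicate $P_{k,w}$ and $\lfloor n^{s'}\rfloor$ uniformly random hyperedges has distinguishing advantage at most $n^{-a}$.
2. For every constant $c>1$, there is an ensemble of generators in $\mathrm{NC}^0$ that stretches $n$ uniform bits to $n^c$ bits with negligible distinguishing advantage.

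**One hard parameter setting suffices.** For example, one may take $k=3$, $s=1.1$ and $\varepsilon=0.01$. The polynomial-time attacks discussed in [CSZ25] need about $n^{k/2}$ equations or a noise rate below $n^{-1/2}$.

**A reduction with constant sample loss.** Theorem 1.1 follows from an unconditional statement, Theorem 7.3. For every secret $z$, one algorithm converts $O(M)$ noisy $k$-sparse equations in $z$ into $M$ noiseless evaluations of $P_{k,w}$ on $z$ at uniformly random hyperedges. It also converts random labels into random labels. For $M\ge n^{1+\Omega(1)}$, its statistical error is $O(Mn^{-\varepsilon w})$ plus a negligible term.

**Scope.** The argument needs small noise and does not settle the question for sparse LPN at a constant noise rate. It concerns our predicate rather than XOR-MAJ, and its constants are very large. We do not claim subexponential security.

### 1.2 Technical Overview

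The reductions are

$$
\text{sparse LPN}\xrightarrow{\ \S5\ }\text{anchored sparse LPN}\xrightarrow{\ \S4\ }\text{Goldreich's generator}\xrightarrow{\ \S8\ }\text{negligible advantage}.
$$

The predicate cuts its input into $d$ blocks and applies a function $g$ to the vector $y\in\mathbb F_2^d$ of block parities. Noisy equations give an estimate of $y$. The reduction must output $g(y)$ essentially without error. If it simply evaluated $g$ on the estimate, one noisy equation could change the answer.

**I. Choosing the estimate first.** The reduction draws a target $\beta\in\mathbb F_2^d$ before looking at any equation. It then measures $y$ in a way that depends on $\beta$. It keeps the sample, with label $g(\beta)$, only if the estimate equals $\beta$. In a kept sample, $y$ is $\beta$ plus the measurement error. We need this error to stay inside the fiber of $g$ that contains $\beta$.

**II. Making errors move together.** Consider an AND of $b$ bits at $\beta=(0,1,\dots,1)$. If the bits are measured separately, one error on the first bit changes the value. Suppose we instead measure $y_1$ and the sums $y_1+y_i$. An error on $y_1$ now leads to $(1,0,\dots,0)$, and reaching the all-ones point takes $b$ errors.

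Nothing similar protects the all-ones point of an AND. For an OR of many ANDs, however, we can tie each bit of a satisfied term to several spare terms. An error that destroys the satisfied term then satisfies the spare ones. A majority vote among two such functions and one extra bit is exactly balanced and can still be protected at every point.

**III. Correlating errors with sparse equations.** Measuring $y_1+y_i$ directly would require an equation that contains a prescribed tuple of variables. Such an equation is usually absent from the input. Equations through one prescribed variable are plentiful, and we call them *anchored*.

Given an equation on $(p_1,\dots,p_k)$, add to it $k$ further equations anchored at $p_1,\dots,p_k$. The anchors cancel. What remains is an equation on $k(k-1)$ fresh variables that inherits the noise bit of the first equation.

The new equation is $k-1$ times longer than the one it follows, while the output must not reveal which blocks played which role. We therefore give every block length $k(k-1)$. A block that leads is measured as $k-1$ separate equations, each with followers of its own.

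**IV. Restoring the uniform input law.** Measurement methods that depend on $\beta$ slightly bias the kept hyperedges. We remove the bias exactly by solving a linear system of constant size for the law of $\beta$. Its matrix is close to the identity, so the solution is nonnegative.

### 1.3 Applications and Relation to Prior Work

**Source-independent transport.** The strategy comes from Qian [Qia26], who constructs weak pseudorandom functions in $\mathrm{TC}^0$ from LWE. We take three ideas from that work: transporting hidden errors into a fiber by affine maps chosen independently of them, sharing errors between coordinates along a tree, and calibrating the law of the maps by Neumann inversion.

Qian's transport acts on blocks of polynomial dimension. It also relies on the invariance of uniform matrices under invertible maps, which fails for sparse equations. Our additions are a constant-size fiber geometry for Bernoulli noise and its realization by sparse equations.

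Rejection on the observed label is also used by Bogdanov et al. [BGMRR16] for learning with rounding. Equations through a prescribed variable appear in the key-dependent-message argument of [DIJL23]. The tribes function is due to Ben-Or and Linial [BL85].

**Structured seeds.** The constructions of [RVV24, ABCM25] replace local generators in several applications. Theorem 1.1 supplies the original primitive. It is shown in [ABCM25] that, for standard noise distributions, ordinary local generators cannot emulate noisy ones. Our generator does not attempt such an emulation: noise occurs only in the input to the security reduction.

**Random equations and expanders.** Noisy $k$-XOR is easy on certain explicit expanders [BLRS26]. Our assumption concerns only uniformly random equations.

**Learning.** Daniely and Vardi [DV21] derive many learning lower bounds from the assumption that Goldreich's generator is secure at every polynomial stretch for some predicate. Corollary 8.3 derives that assumption itself from sparse LPN.

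**Organization.** Sections 2 and 3 give the definitions and the predicate. Sections 4 and 5 give two generic reductions. Sections 6 and 7 construct the transport that the first of them requires. Section 8 contains the applications. Proofs omitted from the main text are given in full in the appendices.

## 2 Preliminaries

### 2.1 Notation and Probability

Bits are added modulo two. Let $[n]^{(k)}$ be the set of ordered $k$-tuples of distinct elements of $[n]$. Its size is $(n)_k=n(n-1)\cdots(n-k+1)$. For $z\in\mathbb F_2^n$ and a tuple $S$, write $z_S$ for the corresponding tuple of bits and $z(S)$ for their sum. Statistical distance is denoted by $\Delta$.

For a binomial variable $X$ of mean $\lambda$, we use the Chernoff bounds

$$
\Pr[X\le\lambda/2]\le e^{-\lambda/8},\qquad \Pr[X\ge2\lambda]\le e^{-\lambda/3}.
$$

Two sequences of distributions have *advantage at most* $\gamma(n)$ if every family of polynomial-size circuits has distinguishing advantage at most $\gamma(n)$ for all large $n$.

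### 2.2 Sparse Learning Parity with Noise

**Definition 2.1 (Sparse LPN).** The law $\mathsf{LPN}_z(n,m,k,\tau)$ consists of $m$ independent pairs $(S,z(S)+e)$. Here $S$ is uniform in $[n]^{(k)}$, and $e$ is an independent Bernoulli bit of mean $\tau$. We omit the subscript when $z$ is uniform. The law $\mathsf{Null}(n,m,k)$ has the same tuples and independent uniform labels.

Using unordered $k$-sets gives an equivalent problem, since a set can be ordered at random.

**Definition 2.2 (The assumption).** $\mathsf{SLPN}(k,s,\varepsilon)$ states that $\mathsf{LPN}(n,\lfloor n^s\rfloor,k,1/\lceil n^\varepsilon\rceil)$ and $\mathsf{Null}(n,\lfloor n^s\rfloor,k)$ have advantage at most $1/2$.

Noise can always be added, so hardness at any rate $n^{-\Omega(1)}$ implies this assumption for some $\varepsilon>0$.

**Definition 2.3 (Anchored oracles).** A query is an index $p\in[n]$, called the *anchor*. The answer is a pair $(R,\ell)$, where $R$ is a uniform ordered tuple of $k-1$ distinct elements of $[n]\setminus\{p\}$. For the *real oracle* with secret $z$, the label is $\ell=z_p+z(R)+e$, with $e$ Bernoulli of mean $\tau$. For the *null oracle*, $\ell$ is uniform. Every answer uses fresh randomness.

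### 2.3 Local Generators

An *ensemble of $D$-local generators* is a polynomial-time sampler of functions $f$ on $\{0,1\}^n$ in which each output bit reads at most $D$ input bits. Its advantage is that of $(f,f(z))$ against $(f,U)$, where $z$ and $U$ are uniform. It is in $\mathrm{NC}^0$ if $D$ is constant.

**Definition 2.4 (Goldreich's generator).** For $P:\{0,1\}^D\to\{0,1\}$, the law $\mathsf{Loc}_z(n,M,P)$ consists of $M$ independent pairs $(E,P(z_E))$, with $E$ uniform in $[n]^{(D)}$. The hyperedges $E$ describe the generator and $z$ is its seed. Its advantage is measured against $\mathsf{Null}(n,M,D)$, with $z$ uniform.

The following result is used only for part 2 of Theorem 1.1.

**Theorem 2.5 ([AK19, Theorem 2.12]).** For all constants $D\in\mathbb N$, $a>0$ and $c_0,c>1$, there is a constant $D'$ with the following property. Any ensemble of $D$-local generators that stretches $n$ bits to $n^{c_0}$ bits with advantage at most $n^{-a}$ can be converted into an ensemble of $D'$-local generators that stretches $n$ bits to $n^c$ bits with negligible advantage.

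## 3 The Majority-of-Tribes Predicate

Fix integers $k\ge3$ and $w\ge1$, and set

$$
r=k-1,\qquad b=1+rw,\qquad t=1+brw,\qquad d=1+2bt,\qquad D=krd.
$$

Since $b\le kw$ and $t\le k^2w^2$, we have $D\le2k^5w^3$.

**Definition 3.1 (The predicate).** For $u\in\{0,1\}^{t\times b}$, let

$$
\mathrm{Tr}(u)=\bigvee_{i=1}^t\bigwedge_{j=1}^b u_{i,j}.
$$

The rows of $u$ are its *tribes*. Define $g:\{0,1\}^d\to\{0,1\}$ by

$$
g(x,u,u')=\mathrm{Maj}\bigl(x,\ \mathrm{Tr}(u),\ 1-\mathrm{Tr}(u')\bigr),\qquad x\in\{0,1\}.
$$

The predicate $P=P_{k,w}$ cuts its $D$ inputs into $d$ consecutive blocks of length $kr$ and applies $g$ to the block parities.

For a $D$-tuple $E$ with blocks $E_1,\dots,E_d$, put $Y_z(E)=(z(E_1),\dots,z(E_d))$. Thus $P(z_E)=g(Y_z(E))$.

**Lemma 3.2 (Balanced fibers).** The function $g$ equals $1$ on exactly half of its inputs.

*Proof.* The involution $(x,u,u')\mapsto(1-x,u',u)$ complements the three votes and exchanges two of them. It therefore complements $g$. ∎

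## 4 From Anchored Sparse LPN to Random Local Functions

This section defines the transport property and proves the reduction assuming it.

### 4.1 Frames and Fiber Transport

**Definition 4.1 (Frame).** A *frame* is a family $F=(F_{i,j})_{i\in[d],\,j\in[r]}$ of pairwise disjoint subsets of $[d]$ with the following property. Call the members of these sets *followers* and all other coordinates *leaders*. Then $F_{i,j}=\varnothing$ whenever $i$ is a follower.

A *slot* is a pair $(i,j)$ with $i$ a leader and $j\in[r]$. The frame has the following list of *elementary errors* in $\mathbb F_2^d$:

- for each slot $(i,j)$, the indicator vector of $\{i\}\cup F_{i,j}$;
- for each follower $i$, $k$ copies of the indicator vector of $\{i\}$.

The list has at most $kd$ entries. The law $\mathsf{Err}(F,\tau)$ selects each entry independently with probability $\tau$ and adds the selected vectors.

**Definition 4.2 (Fiber transport).** An *$\eta$-accurate transport* for $g$ at noise rate $\tau$ consists of a frame $F(\beta)$ for each $\beta\in\mathbb F_2^d$ and a probability law $\mu$ on $\mathbb F_2^d$. Draw $\beta\sim\mu$, then $\xi\sim\mathsf{Err}(F(\beta),\tau)$, and put $y=\beta+\xi$. We require:

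- **Uniformity.** The vector $y$ is exactly uniform.
- **Fiber preservation.** $\Pr[g(y)\ne g(\beta)]\le\eta$.

### 4.2 Measuring in a Frame

Given a frame $F$ and an anchored oracle, the procedure $\mathsf{Measure}(F)$ builds a hyperedge $E$ and an estimate $\hat y$.

1. **Leaders.** For each slot $(i,j)$, query a fresh uniform anchor $p$ and receive $(R,\ell_{i,j})$. Put $S_{i,j}=(p,R)$. For each leader $i$, set
$$
E_i=(S_{i,1},\dots,S_{i,r}),\qquad \hat y_i=\ell_{i,1}+\dots+\ell_{i,r}.
$$
2. **Followers.** For each follower $i'\in F_{i,j}$, write $S_{i,j}=(p_1,\dots,p_k)$. Make fresh queries at $p_1,\dots,p_k$ and receive $(R_1,\ell_1),\dots,(R_k,\ell_k)$. Set
$$
E_{i'}=(R_1,\dots,R_k),\qquad \hat y_{i'}=\ell_{i,j}+\ell_1+\dots+\ell_k.
$$
3. **Thinning.** Let $q$ be the number of queries made. If $E=(E_1,\dots,E_d)$ has a repeated entry, fail. Otherwise output $(E,\hat y)$ with probability $\bigl((n-1)_r/n^r\bigr)^q$, and fail with the remaining probability.

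Both kinds of block have length $kr$.

**Lemma 4.3 (Measurement).** For every frame $F$ and either oracle:

1. Each $E\in[n]^{(D)}$ is output with probability exactly $n^{-D}$.
2. Conditioned on outputting $E$, the vector $\hat y+Y_z(E)$ has law $\mathsf{Err}(F,\tau)$ for the real oracle. For the null oracle, $\hat y$ is uniform.
3. There are at most $kd$ queries, and any given anchor is queried with probability at most $kd/n$.

The proof is in Appendix A.1. The first property is what hides the frame: the probability of a hyperedge does not depend on $F$.

### 4.3 The Reduction

Fix an $\eta$-accurate transport. A *trial* draws $\beta\sim\mu$ and runs $\mathsf{Measure}(F(\beta))$. If the result is $(E,\hat y)$ with $\hat y=\beta$, the trial succeeds and outputs $(E,g(\beta))$. Otherwise it fails.

**Theorem 4.4 (One noiseless sample).** Let $n\ge D^2$. With either oracle, a trial succeeds with probability at least $2^{-d-1}$. Conditioned on success, its output is within statistical distance $2^d\eta$ of $\mathsf{Loc}_z(n,1,P)$ for the real oracle with any secret $z$. For the null oracle, it is within distance $\eta$ of $\mathsf{Null}(n,1,D)$.

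*Proof.* Put $K(\beta,y)=\Pr[\beta+\xi=y]$, where $\xi\sim\mathsf{Err}(F(\beta),\tau)$. Uniformity says that $\sum_\beta\mu(\beta)K(\beta,y)=2^{-d}$ for every $y$.

Consider the real oracle. Fix $E\in[n]^{(D)}$ and put $y=Y_z(E)$. By Lemma 4.3, the trial draws $\beta$ and succeeds with hyperedge $E$ with probability

$$
\mu(\beta)\,n^{-D}K(\beta,y).
$$

Summing over $\beta$ gives $n^{-D}2^{-d}$, whatever $E$ and $z$ are. Hence the hyperedge of a successful trial is exactly uniform. The success probability is $(n)_Dn^{-D}2^{-d}$, which is at least $2^{-d-1}$ for $n\ge D^2$. Conditioned on success with hyperedge $E$, the label differs from $P(z_E)=g(y)$ with probability

$$
2^d\sum_{\beta:\,g(\beta)\ne g(y)}\mu(\beta)K(\beta,y)\le2^d\eta,
$$

by fiber preservation.

For the null oracle, the probability of drawing $\beta$ and succeeding with $E$ is $\mu(\beta)n^{-D}2^{-d}$. The success probability is therefore the same. Conditioned on success, $E$ is uniform and $\beta\sim\mu$ is independent of it. In the experiment of Definition 4.2, the bit $g(y)$ is unbiased by Lemma 3.2 and differs from $g(\beta)$ with probability at most $\eta$. So $g(\beta)$ is within distance $\eta$ of a uniform bit. ∎

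## 5 From Sparse LPN to Anchored Sparse LPN

Waiting for an equation through a prescribed variable would waste about $n$ samples per query. We avoid this loss by sorting the samples in advance.

**Lemma 5.1 (Serving anchored queries).** Suppose that a procedure makes at most $N$ anchored queries and queries each given anchor with probability at most $N/n$. Then $T$ independent runs can be simulated from $m=4N^2T$ ordinary samples, with statistical error at most

$$
2n\exp\bigl(-NT/(3n)\bigr).
$$

The same efficient simulator realizes the real oracle from $\mathsf{LPN}_z(n,m,k,\tau)$, for every $z$, and the null oracle from $\mathsf{Null}(n,m,k)$.

*Proof sketch.* Put each sample in a queue indexed by its first variable. Supply and demand are both spread evenly over the $n$ queues, so with high probability no queue runs out. Appendix A.2 gives the full proof.

## 6 Fiber Geometry and Protecting Frames

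We now assign to every point a frame in which fewer than $w$ errors cannot change $g$. It is convenient to describe the frame by its effect.

**Definition 6.1 (Guard).** A *guard* at a point $\beta$ consists of:

- a set $H$ of coordinates, called *hubs*;
- pairwise disjoint *groups* of coordinates $G_{i,j}$, for $i\in H$ and $j\in[r]$, all disjoint from $H$;
- a *target bit* $\sigma_{i,j}$ for each group.

A point $y$ *respects* the guard if, for every hub $i$ with $y_i\ne\beta_i$, there is a $j\in[r]$ such that $y$ differs from $\sigma_{i,j}$ on fewer than $w$ coordinates of $G_{i,j}$.

**Lemma 6.2 (From guards to frames).** For every guard at $\beta\in\mathbb F_2^d$, there is a frame such that adding fewer than $w$ of its elementary errors to $\beta$ always gives a point that respects the guard.

*Proof.* For $i\in H$, let $F_{i,j}=\{h\in G_{i,j}:\beta_h\ne\sigma_{i,j}\}$. Leave all other sets empty. This is a frame, and every hub is a leader.

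Suppose the selected errors change a hub $i$. Only the errors of its own slots touch $i$, so the error of some slot $(i,j)$ is selected. That error alone makes $\beta$ equal to $\sigma_{i,j}$ throughout $G_{i,j}$. The errors of all other hub slots avoid $G_{i,j}$, and every remaining elementary error changes a single coordinate. Hence fewer than $w$ coordinates of $G_{i,j}$ differ from $\sigma_{i,j}$ at the end. ∎

**Theorem 6.3 (Guards for majority of tribes).** Every $\beta\in\mathbb F_2^d$ has a guard such that $g(y)=g(\beta)$ for all $y$ that respect it.

*Proof sketch.* A zero of the tribes function is guarded inside each tribe, and a one is guarded by spare tribes. If the bit $x$ decides the majority, we make it a hub whose groups force the dissenting vote to agree. Appendix B gives the full proof.

## 7 Calibrating the Public Randomness

### 7.1 Neumann Inversion

The next lemma is a simple case of the calibration principle of [Qia26].

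**Lemma 7.1 (Calibration).** Let $K$ be a row-stochastic matrix indexed by a finite set $\Omega$. Suppose $K(\beta,\beta)\ge1-\theta$ for all $\beta$, where $\theta\le1/(4|\Omega|)$. Let $\nu$ be the uniform row vector. Then $K$ is invertible, and $\mu=\nu K^{-1}$ is a probability vector.

*Proof.* Every row of $B=\mathrm{Id}-K$ has $\ell_1$ norm at most $2\theta\le1/2$. Thus $K^{-1}=\sum_{j\ge0}B^j$, and

$$
\|\mu-\nu\|_1\le\frac{2\theta}{1-2\theta}\le4\theta\le\frac1{|\Omega|}.
$$

Every entry of $\mu$ is therefore nonnegative. Multiplying $\mu K=\nu$ by the all-ones column shows that the entries sum to one. ∎

**Theorem 7.2 (Constructive transport).** If $\tau\le2^{-d-2}/(kd)$, then $g$ has a $(kd\tau)^w$-accurate transport at noise rate $\tau$. For fixed $k,w$ and rational $\tau$, it is computable in time polynomial in the bit length of $\tau$.

*Proof.* Let $F(\beta)$ be the frame given by Theorem 6.3 and Lemma 6.2. Define $K$ as in the proof of Theorem 4.4. With probability at least $1-kd\tau$ no elementary error is selected. So Lemma 7.1 applies with $\theta=kd\tau$ and gives a law $\mu$ satisfying uniformity.

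For every $\beta$, the value of $g$ can change only if at least $w$ elementary errors are selected. This has probability at most $\binom{kd}{w}\tau^w\le(kd\tau)^w$.

Finally, $K$ has constant size and its entries are fixed polynomials in $\tau$. Exact rational arithmetic computes $\mu$. ∎

### 7.2 The Complete Reduction

**Theorem 7.3 (Main reduction).** Fix $k\ge3$ and $w\ge1$, and put $C=2^{d+4}k^2d^2$. There is a randomized polynomial-time algorithm $\mathcal R$ with the following property. For all $n\ge D^2$, $M\ge1$, rational $\tau\le2^{-d-2}/(kd)$ and $z\in\mathbb F_2^n$,

$$
\Delta\bigl(\mathcal R(\mathsf{LPN}_z(n,CM,k,\tau)),\ \mathsf{Loc}_z(n,M,P_{k,w})\bigr)\le\delta,
$$

$$
\Delta\bigl(\mathcal R(\mathsf{Null}(n,CM,k)),\ \mathsf{Null}(n,M,D)\bigr)\le\delta,
$$

where

$$
\delta=2^d(kd\tau)^wM+3ne^{-M/n}+2^{-n}.
$$

The algorithm receives $n,M,\tau$ and the samples.

*Proof sketch.* Run $2^{d+2}M$ trials, serve their queries by Lemma 5.1, and output the first $M$ successes. Appendix A.3 accounts for the errors.

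## 8 Applications

### 8.1 Local Generators with Negligible Advantage

Definition 2.2 allows constant advantage. A standard rerandomization argument makes the advantage inverse-polynomial when the number of samples is slightly smaller.

**Lemma 8.1 (Amplification).** Suppose a circuit distinguishes $\mathsf{LPN}(n,m,k,\tau)$ from $\mathsf{Null}(n,m,k)$ with advantage at least $\gamma$. Then some circuit has advantage at least $3/4$ on $m\lceil8/\gamma^2\rceil$ samples. Its size is polynomial in $n$, $m$, $1/\gamma$ and the size of the first circuit.

Appendix C proves this lemma and combines it with Theorems 7.3 and 2.5 to prove Theorem 1.1.

### 8.2 Recovering the Seed

**Corollary 8.2 (Search hardness).** In the setting of Theorem 7.3, suppose an algorithm recovers a uniform $z$ from $\mathsf{Loc}_z(n,M,P_{k,w})$ with probability $\rho$. Then, with polynomial overhead, $z$ can be recovered from $\mathsf{LPN}_z(n,CM,k,\tau)$ with probability at least $\rho-\delta$.

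*Proof.* Run the algorithm on the output of $\mathcal R$, which has the same secret. ∎

### 8.3 Hardness of Learning

The main assumption of [DV21] is that, for every $s'>1$, some predicate of constant arity makes Goldreich's generator with $n^{s'}$ random hyperedges pseudorandom with advantage at most $1/3$. Their hyperedges are distributed as in Definition 2.4.

**Corollary 8.3 (The Daniely–Vardi assumption).** Suppose that for every $s>1$ there are $k\ge3$ and $\varepsilon>0$ for which $\mathsf{SLPN}(k,s,\varepsilon)$ holds. Then the main assumption of [DV21] holds.

*Proof.* Given $s'$, apply part 1 of Theorem 1.1 with $s=s'+1$ and $a=1/4$. ∎

Every theorem of [DV21] proved under that assumption therefore holds under this form of sparse LPN. Examples are the hardness of learning DNF formulas with $\omega(1)$ terms, finite automata under the uniform distribution, and depth-3 ReLU networks under the Gaussian distribution.

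## AI Disclosure

This paper, including its proofs, was produced by an AI system. The proofs have not been formally verified.

## Appendix A. Proofs for the Reductions

### A.1 Measurement

*Proof of Lemma 4.3.* **The hyperedge.** Let $q_0$ be the number of slots and $q$ the number of queries. Both depend only on $F$. The entries of $E$ are the $q_0$ anchors chosen in Step 1 and the $r$ indices returned by each query. Hence $D=q_0+rq$.

Fix $E\in[n]^{(D)}$. Together with $F$, it determines every anchor and every returned tuple. Each of these tuples is a possible answer to its query, because its anchor is another entry of $E$ and all entries of $E$ are distinct. Steps 1 and 2 therefore produce $E$ with probability

$$
n^{-q_0}\bigl((n-1)_r\bigr)^{-q}.
$$

Step 3 multiplies this by $\bigl((n-1)_r/n^r\bigr)^q$, giving $n^{-q_0-rq}=n^{-D}$.

**The estimate.** For the real oracle, the noise bits are independent of one another, of all indices, and of the thinning coin. Write $e_{i,j}$ for the noise bit of slot $(i,j)$. For a leader $i$,

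$$
\hat y_i=z(E_i)+\sum_{j=1}^r e_{i,j}.
$$

For a follower $i'\in F_{i,j}$ whose own queries have noise bits $e_1,\dots,e_k$,

$$
\begin{aligned}
\hat y_{i'}&=z(S_{i,j})+e_{i,j}+\sum_{h=1}^k\bigl(z_{p_h}+z(R_h)+e_h\bigr)\\
&=z(E_{i'})+e_{i,j}+\sum_{h=1}^k e_h.
\end{aligned}
$$

Thus $e_{i,j}$ affects exactly the coordinates in $\{i\}\cup F_{i,j}$, and each $e_h$ affects only $i'$. This is the law $\mathsf{Err}(F,\tau)$.

For the null oracle, the labels are uniform and independent of the indices and the thinning coin. The linear map from labels to $\hat y$ is onto. Indeed, the slot labels can set the leader coordinates arbitrarily, and each follower then has a label that appears in no other coordinate. So $\hat y$ is uniform.

**The anchors.** A leader uses $k-1$ queries and a follower uses $k$, so $q\le kd$. An anchor in Step 1 is uniform by construction. An anchor in Step 2 is a fixed entry of some $S_{i,j}$, which is uniform in $[n]^{(k)}$, so it is also uniform. A union bound over the queries completes the proof. ∎

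### A.2 Serving the Queries

*Proof of Lemma 5.1.* The simulator places each sample $((p,R),\ell)$ in queue $p$, as the entry $(R,\ell)$. It answers a query at $p$ with the next unused entry of that queue, and fails if there is none.

For the analysis, take $n$ infinite queues of independent oracle answers, one for each anchor. The $m$ input samples can be generated by repeatedly drawing a uniform $p$ and copying the next entry of infinite queue $p$. The simulator's queue $p$ is then a prefix of the infinite one. Its length is binomial with mean $m/n=4N^2T/n$. This length is below $2N^2T/n$ with probability at most $\exp(-N^2T/(2n))$.

Now execute the $T$ runs on the infinite queues. Every query reads an entry not read before, so these are independent runs with the true oracle. The number of runs that query $p$ is dominated by a binomial variable with parameters $T$ and $N/n$. It exceeds $2NT/n$ with probability at most $\exp(-NT/(3n))$. Each run makes at most $N$ queries, so otherwise queue $p$ is read at most $2N^2T/n$ times.

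Outside these $2n$ bad events, no finite queue is exhausted and the two executions coincide. Each bad event has probability at most $\exp(-NT/(3n))$. ∎

### A.3 The Main Reduction

*Proof of Theorem 7.3.* Put $T=2^{d+2}M$ and $N=kd$, so that $4N^2T=CM$. The algorithm $\mathcal R$ computes the transport of Theorem 7.2, whose accuracy is $\eta=(kd\tau)^w$. It simulates $T$ trials by Lemma 5.1, which applies by part 3 of Lemma 4.3. It outputs the first $M$ successes, and outputs $\bot$ if there are fewer or if the simulator fails.

The following games apply both to real input with a fixed secret and to null input.

**Game 0.** Run $\mathcal R$ with exact internal random choices. It makes $O(T)$ such choices, all with rational probabilities of polynomial bit length. An implementation with fair coins runs in polynomial time and is within distance $2^{-n}$ of this game.

**Game 1.** Answer the queries with the true anchored oracle. By Lemma 5.1, the output law changes by at most

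$$
2n\exp\bigl(-NT/(3n)\bigr)\le2ne^{-M/n}.
$$

**Game 2.** Continue running independent trials until $M$ have succeeded. By Theorem 4.4, the number of successes among the first $T$ trials is binomial with mean at least $2M$. The output law changes by at most $e^{-M/4}\le ne^{-M/n}$.

**Game 3.** Output the target law. In Game 2, the $M$ outputs are independent, and each is distributed as a trial conditioned on success. By Theorem 4.4, replacing them one at a time costs at most $M2^d\eta$.

The four errors add up to at most $\delta$. ∎

## Appendix B. Guards for Majority of Tribes

*Proof of Theorem 6.3.* **Step 1: guarding the tribes function.** We show that every $u\in\{0,1\}^{t\times b}$ has a guard such that $\mathrm{Tr}(y)=\mathrm{Tr}(u)$ for all $y$ that respect it.

Suppose $\mathrm{Tr}(u)=0$. In each tribe, choose a coordinate where $u$ is zero and make it a hub. Split the other $b-1=rw$ coordinates of that tribe into the hub's $r$ groups, each of size $w$ and with target $0$. Let $y$ respect this guard, and consider any tribe. If its hub is unchanged, the tribe contains a zero. If its hub has changed, one of its groups contains fewer than $w$ ones, so again the tribe contains a zero. Hence $\mathrm{Tr}(y)=0$.

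Suppose $\mathrm{Tr}(u)=1$. Choose an all-ones tribe and make its $b$ coordinates the hubs. Split the other $t-1=brw$ tribes into $br$ groups of $w$ whole tribes each, with target $1$, and give $r$ groups to each hub. Let $y$ respect this guard. If no hub has changed, the chosen tribe is still all ones. Otherwise some group contains fewer than $w$ zeros, so one of its $w$ tribes is all ones. Hence $\mathrm{Tr}(y)=1$.

**Step 2: forcing the tribes function.** For each $\sigma\in\{0,1\}$, there are disjoint sets $G_1^\sigma,\dots,G_r^\sigma\subseteq[t]\times[b]$ with the following property. If $y$ differs from $\sigma$ on fewer than $w$ coordinates of some $G_j^\sigma$, then $\mathrm{Tr}(y)=\sigma$.

For $\sigma=1$, let each set consist of $w$ whole tribes. This is possible because $t\ge rw$, and fewer than $w$ zeros leave one of these tribes intact. For $\sigma=0$, let each set contain $w$ coordinates from every tribe. This is possible because $b\ge rw$, and fewer than $w$ ones leave a zero in every tribe.

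**Step 3: guarding the majority.** Write $\beta=(x,u,u')$. The union of guards on disjoint sets of coordinates is a guard, and a point that respects the union respects each part. Since $g(\beta)$ is the majority of three votes, at least one of the two tribes votes equals $g(\beta)$.

If both do, take the union of the guards from Step 1 at $u$ and at $u'$. Both votes are preserved, and so is the majority.

Otherwise exactly one tribes vote equals $g(\beta)$, and $x=g(\beta)$. Guard the agreeing block by Step 1. Let $\sigma$ be the value of $\mathrm{Tr}$ on the dissenting block that would make its vote equal $g(\beta)$. Make the coordinate $x$ an additional hub. Give it the groups $G_1^\sigma,\dots,G_r^\sigma$ in the dissenting block, each with target $\sigma$.

Let $y$ respect this guard. The agreeing tribes vote is preserved. If the coordinate $x$ is unchanged, it supplies a second vote for $g(\beta)$. If it has changed, Step 2 shows that the formerly dissenting block supplies that second vote. In both cases $g(y)=g(\beta)$. ∎

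## Appendix C. Proofs for the Applications

*Proof of Lemma 8.1.* Split the input into $L=\lceil8/\gamma^2\rceil$ batches of $m$ samples. For each batch, draw an independent uniform $z'\in\mathbb F_2^n$ and add $z'(S)$ to the label of every tuple $S$ in that batch.

On real input, the batches become independent copies of $\mathsf{LPN}(n,m,k,\tau)$, with independent uniform secrets. On null input, they are independent copies of $\mathsf{Null}(n,m,k)$.

Run the given circuit on every batch. Compare the fraction of accepting runs with the midpoint of its two acceptance probabilities, which we hardwire to sufficient precision. The fraction has variance at most $1/(4L)$. By Chebyshev's inequality, it deviates from its mean by $\gamma/2$ or more with probability at most $1/(L\gamma^2)\le1/8$. The resulting test has advantage at least $3/4$. Fixing its coins gives the required circuit. ∎

*Proof of Theorem 1.1.* Put $M=\lfloor n^{s'}\rfloor$ and $\tau=1/\lceil n^\varepsilon\rceil$. The hypotheses of Theorem 7.3 hold for all large $n$. Our choice of $w$ gives $\tau^w\le n^{-2s}$. Since $1<s'<s$ and $a<s$,

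$$
\delta=O(n^{s'-2s})+3ne^{-M/n}+2^{-n}=o(n^{-a}).
$$

Suppose a polynomial-size circuit family has advantage greater than $n^{-a}$ against the generator for infinitely many $n$. Compose it with $\mathcal R$, rejecting on $\bot$. For all large such $n$, the composition distinguishes $CM$ sparse LPN samples from null samples with advantage at least

$$
n^{-a}-2\delta\ge n^{-a}/2.
$$

Lemma 8.1 then gives polynomial-size circuits with advantage at least $3/4$ on $O(n^{s'+2a})$ samples. Because $s'+2a<s$, this is at most $\lfloor n^s\rfloor$ for large $n$, and any surplus samples can be ignored. This contradicts $\mathsf{SLPN}(k,s,\varepsilon)$ and proves part 1.

For part 2, apply part 1 with $s'=(1+s)/2$ and $a=(s-1)/8$. It gives an ensemble of constant locality, polynomial stretch and advantage at most $n^{-a}$. Theorem 2.5 converts this into the required ensemble. ∎
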